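# Galois representations for torsion classes on compact hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach Galois representations valued in $\mathrm{GSp}_4(\overline{\mathbb F}_\ell)$ to all systems of Hecke eigenvalues in the mod $\ell$ cohomology of compact congruence hyperbolic 4-manifolds, for $\ell\ge5$ prime to the level and the discriminant. These manifolds are the locally symmetric spaces of the inner forms of $\mathrm{PGSp}_4$ of real rank one, and they are not Shimura varieties. In every dimension we do the same for the first cohomology of congruence manifolds of simplest type over a field $F\neq\mathbb Q$. The proof moves torsion classes into the higher coherent cohomology of Hilbert–Siegel varieties by means of an integral theta kernel.

## Introduction

Buzzard and Gee [BG] predict a Galois representation for every algebraic automorphic representation of a reductive group. Kret and Shin [KS] construct it for cohomological representations of $\mathrm{GSp}_{2n}$ with a Steinberg component. Reciprocity is expected to go further. Following Ash [As], every system of Hecke eigenvalues in the mod $\ell$ cohomology of a locally symmetric space should have a Galois representation, whether or not it lifts to characteristic zero.

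In characteristic zero the trace formula lets one pass to an inner form which has a Shimura variety, as in [KS]. This step is unavailable for torsion classes. Scholze's construction [Sc], which follows [HLTT], requires the space to be a Shimura variety or to lie in the boundary of one. We treat a family of spaces to which it does not apply.

Let $F\ne\mathbb Q$ be a totally real field and $v_0$ a real place. Call a quadratic space $(V,Q)$ over $F$ of dimension $m$ *Lorentzian* if it has signature $(m-1,1)$ at $v_0$ and is positive definite at the other real places. Let $V$ be Lorentzian with $m\ge4$. Put $G=\mathrm{SO}(V)$ and $\mathbb D^\pm=\{z\in V_{v_0}:Q(z)=-1\}$. For a neat level $U=\prod U_v$, the quotient
$$Y_U=G(F)\backslash\big(\mathbb D^\pm\times G(\mathbb A_F^\infty)/U\big)$$
is a compact hyperbolic manifold of dimension $m-1$. For odd $m$, every compact arithmetic hyperbolic manifold of that dimension is commensurable with a component of some $Y_U$.

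Fix a lattice $\Lambda\subset V$ on which $Q$ is integral. Let $S_{\rm bad}$ consist of $2$, the primes ramified in $F$, and the primes below a place where $\Lambda_v$ is not self-dual or $U_v\ne\mathrm{SO}(\Lambda_v)$. We assume throughout:

**(Good)** $\ell\ge5$ and $\ell\notin S_{\rm bad}$.

Put $k=\overline{\mathbb F}_\ell$. For $v$ not above $S_{\rm bad}\cup\{\ell\}$, let $\Phi_v(X)$ be the Hecke polynomial whose Satake transform is
$$\det\big(X-q_v^{(m-2)/2}\,\mathrm{std}(s_v)\big).$$
It has degree $d=2\lfloor m/2\rfloor$. Let $\mathbb T$ be the $k$-algebra generated by the coefficients of the $\Phi_v$. A continuous semisimple representation $\rho:\mathrm{Gal}_F\to\mathrm{GL}_d(k)$ is *attached* to a maximal ideal $\mathfrak m\subset\mathbb T$ if:

1. at every such $v$ it is unramified, and $\rho(\mathrm{Frob}_v)$ has characteristic polynomial $\Phi_v \bmod \mathfrak m$;
2. it preserves a perfect pairing with multiplier $\mathrm{cyc}^{m-2}$, which is alternating for odd $m$ and symmetric for even $m$.

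**Theorem A.** *Let $m=5$, so that $G$ is an inner form of $\mathrm{PGSp}_4$. Every $\mathfrak m$ occurring in $H^*(Y_U,k)$ has an attached representation $\mathrm{Gal}_F\to\mathrm{GSp}_4(k)=\mathrm{GSpin}_5(k)$.*

**Theorem B.** *Let $m\ge4$. Every $\mathfrak m$ occurring in $H^1(Y_U,k)$ or $H^{m-2}(Y_U,k)$ has an attached representation.*

For $m=4$, Theorem B covers all of the cohomology. In that case $G$ is isogenous to the norm one group of a quaternion algebra over a field that is neither totally real nor CM.

Both theorems rest on a case of functoriality for torsion classes. Call a class in $H^1(Y_U,k)$ *congruence* if it vanishes at some deeper level. Let $\iota$ be the involution $z\mapsto-z$ of $Y_U$. Let $X_{n,K}$ be the Hilbert–Siegel variety of genus $n$ and level $K$, and let $\mathcal M_V$ be the line bundle of weight $m/2$ on it defined in §3.

**Theorem C.** *Let $\varphi\in H^1(Y_U,k)$ be a non-congruence eigenclass with $\iota\varphi=-\varphi$. Let $p\notin S_{\rm bad}\cup\{\ell\}$ be a prime, and put $n=m+3$. There is a level $K$, hyperspecial above $p$ and $\ell$, such that the theta transfer (3.2) of the eigenvalues of $\varphi$ occurs in $H^5(X_{n,K},\mathcal M_V\otimes k)$.*

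These results fall short of the full conjecture in three ways. In dimension at least five we do not reach the degrees $2\le i\le m-3$. We treat maximal ideals, not the whole Hecke algebra. For even $m$ the Frobenius classes are determined only up to $\mathrm O_m$-conjugacy; for $m=4$ we obtain the Asai representation, not the expected two-dimensional one.

Like [KS], Theorems A and B use Arthur's classification [Ar] and inherit its dependence on the twisted weighted fundamental lemma. Theorem C does not.

**Earlier work.** Harris, Soudry and Taylor [HST] used the theta lift from $\mathrm O(3,1)$ to construct Galois representations in characteristic zero, and the twisting argument of §8 follows theirs. Treumann and Venkatesh [TV] obtain functorial transfers of torsion classes by Smith theory, which for orthogonal groups reaches $\mathrm{GL}_m$ when $\ell=2$. Our kernel is an algebraic form of that of Kudla and Millson [KM]. Its construction by equivariant coherent cohomology is modelled on Kings and Sprang [KSp]. For recent work on Kudla–Millson classes and on secondary invariants of special cycles, see [Ge] and [Ch].

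**Idea of proof.**

*Step 1: Find a closed geodesic.* A non-congruence class has nonzero period on a closed geodesic coming from a torus $T=\mathrm{SO}(1,1)$ over $F$ (§2). We use commuting lifts of local groups, a method from the congruence subgroup problem [PR], [RV].

*Step 2: Construct the kernel.* If $A$ is an abelian scheme with real multiplication, then $Q$ defines a non-ample line bundle on $A\otimes\Lambda$, and the arithmetic group acts on it. Restriction to the origin gives an integral class on $Y_U\times X_{n,K}$ (§3). Its Fourier–Jacobi coefficients are sums of periods over the class group of $T$ (§4).

*Step 3: Separate the terms of the sum.* In genus $m-2$ the sum is unweighted and might vanish. Each further variable weights it by a theta function with values in $H^1$ of a Hilbert modular variety, in weight one. We bound the divisibility of these classes by a Selmer group (§6), using a relation with the logarithm of a unit like the one in [DHRV]. We make the Selmer group small by a twist of large $\ell$-power order (§5). With five further variables the twists cancel and the sum is nonzero (§8).

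## Notation

- $\mathrm{Gal}_E$ is the absolute Galois group of $E$, and $\mathrm{Gal}_{E,S}$ is its largest quotient unramified at all finite places outside $S$. The set $S$ need not contain the places above $\ell$.
- $\mathrm{Frob}_v$ is arithmetic Frobenius, and $\mathrm{cyc}$ is the mod $\ell$ cyclotomic character.
- $\mathcal O_N=W(k)[\mu_{\ell^N}]$ has uniformizer $\varpi$, and $R_N=\mathcal O_N/\ell$. This is a self-injective $k$-algebra of length $\ell^{N-1}(\ell-1)$. We fix compatible embeddings $\mathcal O_N\subset\mathbb C$.
- $\mathfrak o=\mathcal O_F\otimes\mathbb Z_{(\ell)}$, and $\mathbb A$ is the ring of finite adèles of $F$ away from $\ell$.
- Quadratic spaces come with a self-dual $\mathfrak o$-lattice $V_{\mathfrak o}$. A *lattice* is an $\mathcal O_F$-lattice with localization $V_{\mathfrak o}$ on which $Q$ is integral.
- $\mathbb D$ is one sheet of $\mathbb D^\pm$, and $\mathrm{sgn}:\mathrm O(V)(F)\to\{\pm1\}$ is the action on the sheets. A superscript $+$ denotes its kernel. By weak approximation, $Y_U=G(\mathfrak o)^+\backslash(\mathbb D\times G(\mathbb A)/U)$.
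- For a tuple $x$ of vectors spanning a positive definite subspace, $\mathbb D_x=\mathbb D\cap x^\perp$. It is co-oriented by $x$.

## 1. First reductions

The operators in $\mathbb T$ are self-adjoint for Poincaré duality, so $H^i$ and $H^{m-1-i}$ have the same eigenvalues. By the Hochschild–Serre spectral sequence we may shrink $U$ above $S_{\rm bad}$. **We assume from now on that $U_v$ is pro-$p$ at each place $v$ above a prime $p\in S_{\rm bad}$.**

A quadratic Hecke character $\chi$ of $F$ defines a function $[z,g]\mapsto\chi_{v_0}(\pm1)\chi(\mathrm{sn}\,g)$ at sufficiently deep level. Here $\mathrm{sn}$ is the spinor norm and the sign records the sheet of $z$. Multiplication by this function replaces $s_v$ by $\chi(v)s_v$, and multiplies the eigenvalue of $\iota$ by $\chi_{v_0}(-1)$.

**Lemma 1.1.** *If $\mathfrak m$ occurs in $H^0$, or kills a nonzero congruence class in $H^1$, then it has an attached representation.*

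*Proof.* By strong approximation, $H^0$ is spanned by the functions above. For the function given by $\chi$, take $\chi\otimes\bigoplus_{i=0}^{m-2}\mathrm{cyc}^i$. If $m$ is even, add $\chi\,\mathrm{cyc}^{(m-2)/2}$ times the discriminant character of $V$.

For $v$ not above $S_{\rm bad}$, the group $\mathrm{Spin}(\Lambda_v)$ has no quotient of order $\ell$, and its image has index $2$ in $U_v$. So a congruence class vanishes at a normal level $U'$ which differs from $U$ only above $S_{\rm bad}$. It then comes from $H^1(U/U',H^0(Y_{U'},k))$, so $\mathfrak m$ occurs in $H^0(Y_{U'},k)$. ∎

## 2. Periods on closed geodesics

Let $\widetilde G=\mathrm{Spin}(V)$, and let $\Gamma=\widetilde G(F)\cap\prod\widetilde U_v$ be a torsion-free congruence subgroup. Let $\Sigma_0$ be a finite set of odd places, containing those above $\ell$, at which $\Lambda_v$ is self-dual and $\widetilde U_v=\mathrm{Spin}(\Lambda_v)$. Let $\mathcal X$ be the set of totally positive $x\in V$ such that $x\in\Lambda_v$ and $Q(x)$ is a unit for all $v\in\Sigma_0$. Put $H_x=\mathrm{Spin}(x^\perp)$.

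**Proposition 2.1.** *Let $m\ge4$. If $\varphi:\Gamma\to\mathbb F_\ell$ is a non-congruence homomorphism, then so is its restriction to $\Gamma\cap H_x$ for some $x\in\mathcal X$.*

*Proof.* Suppose that all these restrictions are congruence.

For a set $\Sigma$ of finite places put $\Delta_\Sigma=\widetilde G(F)\cap\prod_{v\notin\Sigma}\widetilde U_v$. It is dense in the restricted product $\widetilde G_\Sigma$ of the groups $\widetilde G_v=\widetilde G(F_v)$, $v\in\Sigma$. Put
$$M_\Sigma=\varinjlim_{U'\subset\widetilde G_\Sigma}\mathrm{Hom}(\Delta_\Sigma\cap U',\mathbb F_\ell).$$
This is a smooth representation of $\widetilde G_\Sigma$. Write $M$ for $M_\Sigma$ when $\Sigma$ contains all finite places. We must show that $\varphi=0$ in $M$.

The kernel of $M_\Sigma\to M$ consists of the homomorphisms on $\prod_{v\notin\Sigma}\widetilde U_v$, and $\widetilde G_\Sigma$ acts trivially on it. For a subrepresentation $M'\subset M_\Sigma$, complete $\Delta_\Sigma$ with respect to the kernels of the homomorphisms representing elements of $M'$. This gives an extension
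$$1\to M'^\vee\to\widehat\Delta\to\widetilde G_\Sigma\to1.\tag{2.1}$$

Let $E$ be the discriminant field of $V$ for even $m$, and $E=F$ for odd $m$. Choose a prime $p_0\ne\ell$ unramified in $E$ with $p_0\equiv1 \bmod [E:\mathbb Q]!$, and a primitive root $g_0$ modulo $p_0$. Let $\mathcal P$ be the set of places $v$ split in $E$ such that $q_v\equiv g_0\bmod p_0$ and $q_v\equiv2\bmod\ell$. Remove from it $\Sigma_0$ and the finitely many places where the data are ramified.

For $v\in\mathcal P$ the number $q_v$ is not a perfect power, so $F_v=\mathbb Q_{q_v}$. Also $V_v$ is split. The groups $\widetilde G_v$ and $H_x(F_v)$ are therefore perfect, with no proper open normal subgroup. Since $\ell\nmid q_v(q_v^2-1)$, their central extensions by pro-$\ell$ groups split uniquely [Mo], [PRa].

**Step 1.** *A class $\psi\in M$ fixed by $\widetilde G_v$ for almost all $v\in\mathcal P$ is zero.*

Shrink $\Gamma$ so that $\psi$ is defined on it, and let $\Sigma\subset\mathcal P$ be the set of places in question. In $M_\Sigma$, the map $a\mapsto(a-1)\psi$ is a homomorphism from $\widetilde G_v$ to $\ker(M_\Sigma\to M)$, so it vanishes. Hence (2.1) is central for $M'=\mathbb F_\ell\psi$. It splits, and so $\psi$ extends to a homomorphism on $\Delta_\Sigma$.

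We now apply [PR, Theorem B]. It concerns an absolutely almost simple simply connected group satisfying the Margulis–Platonov conjecture. The congruence kernel is trivial when the set of inverted places contains no anisotropic finite place, and contains almost all of a generalized arithmetic progression of places split in the field over which the group becomes inner. This applies to $\widetilde G$ for $m\ge5$, and to the quaternionic norm one group over $E$ for $m=4$. Thus $\psi$ is congruence.

**Step 2.** *If $v_1,v_2\in\mathcal P$ have different residue characteristics, then $(a_1-1)(a_2-1)\varphi=0$ for all $a_i\in\widetilde G_{v_i}$.*

Take $\Sigma=\{v_1,v_2\}$ and $\Delta=\Delta_\Sigma$. Let $M'$ be generated by $\varphi$, and put $N=M'^\vee$. The set $\mathcal X$ is stable under $\Delta$, so every element of $M'$ restricts to a congruence class on each $H_x$. The closure of $\Delta\cap H_x$ in $\widehat\Delta$ is thus a central extension of $H_x(F_{v_1})\times H_x(F_{v_2})$. We get continuous lifts $s_{x,i}:H_x(F_{v_i})\to\widehat\Delta$ with commuting images.

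Call $x,y\in\mathcal X$ *adjacent* if they span a positive definite plane, that is, if $\mathbb D_x$ and $\mathbb D_y$ cross. Put $H_{xy}=H_x\cap H_y$. The closure of $\Delta\cap H_{xy}$ has finite index in $H_{xy}(F_{v_1})\times H_{xy}(F_{v_2})$. For $m\ge5$ this is strong approximation. For $m=4$ the group $H_{xy}$ is a one-dimensional torus with a unit of infinite order. The closure of the powers of that unit is open, because the $v_i$ have degree one and different residue characteristics. The index is finite by finiteness of class numbers.

An element $t$ of this closure lifts to an element $\hat t$ of the closure in $\widehat\Delta$. Since $N$ has exponent $\ell$, we have $\hat t^\ell=s_x(t^\ell)=s_y(t^\ell)$. So $s_{x,i}=s_{y,i}$ on an open subgroup $J_{xy,i}$ of $H_{xy}(F_{v_i})$ which contains a power of every element.

We claim that *for adjacent $x,y$ the images of $s_{x,1}$ and $s_{y,2}$ commute.* By weak approximation choose $z\in\mathcal X$ adjacent to both and outside their span, such that $\{x,z\}^\perp$ is isotropic at $v_1$ and $\{y,z\}^\perp$ is isotropic at $v_2$. The Lie algebras of $H_{xy}$ and $H_{xz}$ generate that of $H_x$, as one checks at a definite real place. So $J_{xy,1}$ and $J_{xz,1}$ generate an open subgroup of $H_x(F_{v_1})$.

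That subgroup contains a non-compact element of a split $\mathrm{Spin}(1,1)$. It therefore contains the unipotent radicals of two opposite parabolic subgroups, and so it is all of $H_x(F_{v_1})$. Likewise $J_{xy,2}$ and $J_{yz,2}$ generate $H_y(F_{v_2})$. Each of the four pairs of generating subgroups lifts through a single one of $s_x,s_y,s_z$, and so commutes. This proves the claim.

Let $N_2\subset N$ be the subgroup fixed by $\widetilde G_{v_2}$. For a real hyperplane $D\subset\mathbb D$, let $A_D\subset\widehat\Delta$ be generated by the images of the $s_{x,1}$ for which $\mathbb D_x$ crosses $D$.

If $x$ ranges over the elements of $\mathcal X$ in a nonempty open set of positive vectors at $v_0$, then $x$ ranges over a dense subset of $V_{v_i}$. The groups $H_x(F_{v_i})$ then generate $\widetilde G_{v_i}$, and the product map for finitely many of them is a submersion at the identity. In particular $A_D$ maps onto $\widetilde G_{v_1}$.

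Any given element of $A_D$ commutes with the image of $s_{y,2}$ for all $\mathbb D_y$ close enough to $D$. Hence $A_D\cap N\subset N_2$. So $A_D$ defines a continuous lift $\widetilde G_{v_1}\to\widehat\Delta/N_2$.

Any two hyperplanes are crossed by a common nonempty open set of hyperplanes, so this lift does not depend on $D$. It is therefore equivariant under $\Delta$, and by continuity under $\widehat\Delta$. Thus it commutes with $N/N_2$, which is the assertion of Step 2.

**Conclusion.** For $v\in\mathcal P$ and $a\in\widetilde G_v$, Steps 1 and 2 give $(a-1)\varphi=0$ in $M$. By Step 1 again, $\varphi=0$ in $M$. ∎

**Corollary 2.2.** *If $\varphi$ is non-congruence, there are $\gamma\in\Gamma$ with $\varphi(\gamma)\neq0$ and an orthogonal decomposition $V=W\oplus P$ such that:*

1. *$P$ is a Lorentzian plane, and $\gamma$ fixes $W$ pointwise;*
2. *$\Lambda_v=(\Lambda_v\cap W_v)\oplus(\Lambda_v\cap P_v)$ for $v\in\Sigma_0$;*
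3. *the eigenvalues of $\gamma$ on $P$ are not $\ell$-th powers in the discriminant field of $P$.*

*Proof.* Add to $\Sigma_0$ a good place $w$ with $q_w\equiv1\bmod\ell$. Repeated use of Proposition 2.1 reduces us to $m=3$. Every nontrivial $\gamma$ is then hyperbolic, which gives (1).

By strong approximation $\Gamma$ maps onto $\prod_{v\in\Sigma_0}\mathrm{SL}_2(\mathbb F_{q_v})$. This group has no quotient of order $\ell$, so every coset of $\ker\varphi$ maps onto it. Choose $\gamma\notin\ker\varphi$ which is regular semisimple modulo each $v\in\Sigma_0$, and has a generator of $\mathbb F_{q_w}^\times$ as an eigenvalue modulo $w$. This gives (3). The eigenvalue $1$ of $\gamma$ on $V$ is simple modulo $v$, which gives (2). ∎

## 3. The theta kernel

Fix a trivialization of the roots of unity of order prime to $\ell$. For a compact open $K\subset\mathrm{Sp}_{2n}(\mathbb A)$, let $X_{n,K}$ be the stack over $W(k)$ classifying the following data:

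- an abelian scheme $A$ of dimension $n[F:\mathbb Q]$ with $\mathcal O_F$-action, up to prime-to-$\ell$ isogeny;
- an $\mathcal O_F$-linear prime-to-$\ell$ polarization $\lambda$;
- a symplectic level structure modulo $K$.

For neat $K$ it is a connected component of a PEL Shimura variety. It is smooth with geometrically connected fibres [La1]. By Koecher's principle its global functions are constant. Write $X_n$ for the stack of principally polarized objects, and $\omega$ for the determinant of the Hodge bundle.

In this section $V$ has any dimension $m$, and is either positive definite ($e=0$) or Lorentzian ($e=1$). For a lattice $\Lambda$ choose an $\mathcal O_F$-valued bilinear form $b$ with $b(x,x)=Q(x)$. On $\pi:A\otimes_{\mathcal O_F}\Lambda\to X_n$, let $\mathcal L$ be the pullback of the Poincaré bundle along $(1,b\otimes\lambda)$. It is symmetric, rigidified and independent of $b$. So $\mathrm O(\Lambda)$ acts on it.

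The bundle $\mathcal L$ is non-degenerate of index $ne$ and of degree prime to $\ell$. By Mumford's index theorem, $R\pi_*\mathcal L=\Theta(A,\Lambda)[-ne]$ for a vector bundle $\Theta(A,\Lambda)$ whose formation commutes with base change. Let $\Theta(A)$ be the direct limit of these bundles as $\Lambda$ shrinks. Restriction to the zero section gives a morphism
$$\mathrm{ev}:\Theta(A)[-ne]\to\mathcal O\tag{3.1}$$
in the $\mathrm O(V)(\mathfrak o)$-equivariant derived category. It is functorial for prime-to-$\ell$ quasi-isogenies preserving $\lambda$. By the Künneth formula it is multiplicative for orthogonal sums of spaces and for products of abelian schemes.

Write $\mathcal S(V^n)$ for the $W(k)$-valued Schwartz functions on $V(\mathbb A)^n$.

**Lemma 3.1.**

1. *On the tower of the $X_{n,K}$ we have $\Theta(A)=\mathcal M_V^{-1}\otimes\mathcal S(V^n)$. Here $\mathcal M_V$ is a line bundle equivariant for the metaplectic group, which acts on $\mathcal S(V^n)$ by the Weil representation.*
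2. *An element $g\in\mathrm O(V)(\mathfrak o)$ acts by $\mathrm{sgn}(g)^n$ times $f\mapsto f\circ g^{-1}$.*
3. *If $m$ is even, then $\mathcal M_V\simeq\omega^{m/2}$ equivariantly for $\mathrm{Sp}_{2n}(\mathbb A)$.*

*Proof.* (1) The bundle $\Theta(A,\Lambda)$ is a representation of weight one of the theta group of $\mathcal L$. By Riemann–Roch it has the rank of the irreducible one. In the limit, the symmetry of $\mathcal L$ and the level structure identify the theta group with the Heisenberg group of $\mathbb A^{2n}\otimes V$ [Mu]. Now apply the Stone–von Neumann theorem [MB, Ch. V].

(2) The two actions normalize the Heisenberg group in the same way, so they differ by a constant. Reflections generate $\mathrm O(V)(\mathfrak o)$, so by Künneth we may take $m=1$ and $g=-1$. For small $\Lambda$ the bundle $\mathcal L$ is totally symmetric. The holomorphic Lefschetz formula then gives $\mathrm{tr}(g\mid\Theta(A,\Lambda))=(-1)^{ne}2^{\dim A}$. On the other hand $f\mapsto f(-x)$ has positive trace on the corresponding space of functions on $(\Lambda^\vee/\Lambda)^n$.

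(3) For even $m$ the Weil representation descends to $\mathrm{Sp}_{2n}(\mathbb A)$. Put $\mathcal N=\mathcal M_V^{-1}\otimes\omega^{m/2}$. As $\mathcal L$ is symmetric, $\pi_*(c_1(\mathcal L)^j)$ vanishes rationally unless $j$ is the relative dimension. Grothendieck–Riemann–Roch then shows that $\mathcal N$ is torsion on $X_{n,K,\mathbb C}$.

A generator of a power $\mathcal N^a$ is unique up to a constant. It is therefore invariant, since $\mathrm{Sp}_{2n}(\mathbb A)$ has no nontrivial smooth character. Its $a$-th roots form an equivariant $\mu_a$-torsor on the tower. By complex uniformization, this torsor is given by a character of the perfect group $\mathrm{Sp}_{2n}(\mathfrak o)$. So $\mathcal N$ is trivial on the generic fibre. A generator is again invariant. After scaling it extends to a generator over $W(k)$, because the special fibre is irreducible. ∎

We let $G(\mathbb A)$ act on $\Theta(A)$ through $\mathcal S(V^n)$. This action descends to $X_n$.

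Let $V$ be Lorentzian. Let $Z$ be a space over $X_n$, let $\mathcal E$ be a vector bundle on $Z$, and let $f$ be a $U$-invariant section of $\Theta(A)\otimes\mathcal E$. By (2), the sections $gf$ for $g\in G(\mathbb A)/U$ form a $G(\mathfrak o)^+$-invariant family. Applying (3.1) gives the *theta kernel*
$$\theta(f)\in H^n(Y_U\times Z,\mathcal E).$$
For $\sigma\in H_j(Y_U,R_N)$ we obtain the slant product $\theta(f)/\sigma\in H^{n-j}(Z,\mathcal E\otimes R_N)$. We use the same notation for a single group $\Gamma\subset G(\mathfrak o)^+$ fixing $f$.

Suppose $2n\ge m$. Define the *theta transfer* of a Satake parameter $s_v$ to be
$$\eta(v)\cdot\Big(\mathrm{std}(s_v)\oplus\mathrm{diag}\big(q_v^{n-m/2},q_v^{n-m/2-1},\dots,q_v^{m/2-n}\big)\Big).\tag{3.2}$$
Here $\eta$ is the quadratic character attached to $V$ by the Weil representation. The parameter lies in $\mathrm{SO}_{2n+1}$ for even $m$ and in $\mathrm{Sp}_{2n}$ for odd $m$. Rallis [Ra] shows that, at unramified places, the two spherical Hecke algebras act on the characteristic function of $\Lambda_v^n$ compatibly with (3.2); see also [MVW, Ch. 5].

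The morphism (3.1) is equivariant and commutes with traces along finite étale covers. Hence, at the places where $f$ is spherical, **the map $\sigma\mapsto\theta(f)/\sigma$ sends eigenclasses to eigenclasses with the transferred parameters**. This applies in particular to the tautological section over $X_n$ with $\mathcal E=(\Theta(A,\Lambda)^U)^\vee$.

## 4. Fourier–Jacobi coefficients

Let $V$ be Lorentzian and $1\le r\le\min(n,m-1)$. Let $B$ be a principally polarized object of genus $n-r$ over a smooth $\mathcal O_N$-scheme $X'$. Let $C=B^r$, with universal point $c$. Let $Z\to C$ be the torsor of symmetric $\mathcal O_F$-bilinear trivializations $\tau$ of the Poincaré biextension on $c\times c$.

Then $\mathcal O_Z=\bigoplus_\nu\Psi_\nu$, where $\nu$ runs over the integral quadratic forms in $r$ variables and the $\Psi_\nu$ are line bundles on $C$. A tuple $x\in\Lambda^r$ gives a form $Q(x)$ and a point $cx=\sum c_i\otimes x_i$ of $B\otimes\Lambda$. We have $(cx)^*\mathcal L=\Psi_{Q(x)}$.

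Put $\langle x\rangle=\mathrm{Tr}_{F/\mathbb Q}\sum Q(x_i)$. Multiply $\tau$ by the power of a variable $\mathsf t$ which scales $\Psi_{Q(x)}$ by $\mathsf t^{\langle x\rangle}$. Let $\mathcal Z$ be the adic space obtained from the formal scheme $Z[[\mathsf t]]$ by inverting $\mathsf t$.

Mumford's construction ([FC, Ch. III], [La1, Ch. 4–6]) gives a principally polarized $A$ of genus $n$ over $\mathcal Z$. It is the quotient of a semi-abelian scheme $\mathcal G$, with abelian part $B$, by the period group $\mathcal O_F^r$. A function on $\mathcal Z$ has a $\nu$-th coefficient in $\Psi_\nu$, taken at $\mathsf t^{\langle x\rangle}$ where $Q(x)=\nu$.

**Proposition 4.1.** *Let $f'$ be a Schwartz function supported in $\widehat\Lambda^r$. Let $f''$ be a section of $\Theta(B,\Lambda)\otimes\mathcal E$ over $X'$. There is a section $s(f'\otimes f'')$ of $\Theta(A)\otimes\mathcal E$ over $\mathcal Z$ with the following properties.*

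1. *After trivializing the Tate module compatibly with the degeneration, $s$ is a multiple of the identification $\mathcal S(V^r)\otimes\mathcal S(V^{n-r})=\mathcal S(V^n)$. In particular $s$ commutes with $G(\mathbb A)$.*
2. *Let $\Gamma\subset G(\mathfrak o)^+$ be a torsion-free arithmetic group fixing $\Lambda$, $f'$ and $f''$. Let $\sigma\in H_r(\Gamma,R_N)$, and let $\nu$ be totally positive definite. Up to a fixed sign, the $\nu$-th coefficient of $\theta(s(f'\otimes f''))/\sigma$ is*
$$\sum_{x\in\Gamma\backslash\Lambda^r,\ Q(x)=\nu}f'(x)\,\big(\sigma\cdot[\Gamma_x\backslash\mathbb D_x]\big)\,(cx)^*f''\ \in H^{n-r}(C,\Psi_\nu\otimes\mathcal E\otimes R_N).$$

*Proof.* Choose a $\Gamma$-stable lattice $\Lambda'\subset\Lambda$ such that $f'$ is invariant under translation by $\Lambda'^r$. Then $A\otimes\Lambda'=(\mathcal G\otimes\Lambda')/\Lambda'^r$.

Sections of $\mathcal L$ on $\mathcal G\otimes\Lambda'$ are convergent series indexed by the character group $(\Lambda'^\vee)^r$ of the toric part. For $x\in\Lambda^r$ let $p_x:B\otimes\Lambda'\to B\otimes\Lambda$ be the natural isogeny followed by translation by $cx$. We write the term of index $x$ as $\mathsf t^{\langle x\rangle}a_x$, where $a_x$ is a section of $p_x^*\mathcal L$. In this normalization a period $y\in\Lambda'^r$ acts by shifting the index by $y$ and translating by $cy$.

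Put $E=\Lambda^r\otimes_{\mathbb Z}\mathbb R$. Call a subset of $E$ *positive* if $\langle x\rangle\ge a|x|^2-a'$ on it, for some $a,a'>0$. Let $\mathcal F$ be the Zariski sheaf on $(B\otimes\Lambda')\times_{X'}C$ of families $(a_x)_{x\in\Lambda^r}$ with positive support. The corresponding series converge on all of $\mathcal G\otimes\Lambda'$.

A finite affine Čech cover shows that the cohomology of $\mathcal F$ relative to $C$ is concentrated in degree $n-r$. There it consists of the families of classes with positive support. Let $\mathcal H$ be the group of functions $\Lambda^r\to\mathbb Z$ with positive support. Then
$$h\longmapsto\big(h(x)f'(x)\,p_x^*f''\big)_x\tag{4.1}$$
maps $\mathcal H$ to this cohomology, tensored with $\mathcal E$, equivariantly for $\Lambda'^r\rtimes\Gamma$.

We next construct a class $u\in H^r(\Lambda'^r\rtimes\Gamma,\mathcal H)$. Consider the co-oriented submanifold of codimension $r$
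$$\mathcal D=\{(x,z)\in E\times\mathbb D:\ x_i\perp z\text{ at }v_0\text{ for all }i\}.$$
Choose a $\Gamma$-invariant singular cocycle $u_0$ which represents its Thom class and vanishes on simplices missing $\mathcal D$. For a simplex $\Delta$ in $E\times\mathbb D$ put $u(\Delta)(x)=u_0(x-\Delta)$.

The form $\langle\cdot\rangle$ is positive definite on the fibres of $\mathcal D$, uniformly for $z$ in a compact set. So $u(\Delta)\in\mathcal H$. The group acts freely on the contractible space $E\times\mathbb D$, so $u$ defines the required class.

The image of $u$ under (4.1) gives a $\Gamma$-equivariant class of degree $n$ in the cohomology of $\mathcal L\otimes\mathcal E$ on $A\otimes\Lambda'$. By GAGA this is a $\Gamma$-invariant section of $\Theta(A,\Lambda')\otimes\mathcal E$. We call it $s(f'\otimes f'')$. The construction is compatible with changing the lattices.

For (1), pass to the cover of $\mathcal Z$ on which all prime-to-$\ell$ torsion points are defined. There the construction makes sense for arbitrary $f'$ and $f''$. The Heisenberg group is generated by elements of three kinds:

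- torsion points of the torus, which multiply $f'$ by a character;
- lifts of torsion points of $B\otimes\Lambda'$, which act on $f''$;
- division points of the periods, which translate both $f'$ and $u$.

A translate of $u$ is cohomologous to $u$, by a straight-line homotopy. So $s$ intertwines the Heisenberg representations, and (1) follows from Schur's lemma.

For (2), note that $\theta(s(f'\otimes f''))$ is obtained by restricting $u$ to $\Gamma$ and evaluating the series at the origin. The $\nu$-th coefficient only involves the indices with $Q(x)=\nu$. On that set the elements of $\mathcal H$ have finite support, and the $x$-component of $u|_\Gamma$ is the Thom class of $\mathbb D_x$. The cap product with $\sigma$ is therefore
$$\sum_x(\sigma\cdot[\Gamma_x\backslash\mathbb D_x])[x]\in H_0\Big(\Gamma,\bigoplus_{Q(x)=\nu}R_N[x]\Big).$$
Finally, the value of $p_x^*f''$ at the origin is $(cx)^*f''$. ∎

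## 5. A Selmer group estimate

Let $P$ be a Lorentzian plane with discriminant field $L$. Then $T=\mathrm{SO}(P)$ is the norm one torus of $L/F$. The field $L$ is unramified at $\ell$. It has two real places and, since $F\ne\mathbb Q$, at least one complex place.

A character $\xi$ of $T(\mathbb A)$ of finite order is *even* if it is trivial on $T(\mathfrak o)$, and *odd* if it equals $\mathrm{sgn}$ there. In either case it defines a character of $T(F)\backslash T(\mathbb A_F)$. Let $\tilde\xi$ be the character of $\mathrm{Gal}_L$ corresponding to $a\mapsto\xi(a/\bar a)$. It is unramified at $\ell$, has the same order as $\xi$, and is inverted by conjugation.

**Proposition 5.1.** *Let $\alpha$ be an odd character whose order is prime to $\ell$ and divisible by a power of $2$ greater than $\ell+1$. Let $\chi$ be the reduction of $\tilde\alpha$. Let $S$ be a finite set of places of $F$, prime to $\ell$, outside which $\chi$ is unramified. Assume that $\chi$ is neither trivial nor cyclotomic at any place above $S$.*

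*Then there is an integer $b_0$ with the following property. For every $N\geq 1$ there are a finite set $\mathcal Q$ of split places, avoiding any prescribed finite set, and an even character $\Xi$ with $\Xi^{\ell^N}=1$, unramified outside $\mathcal Q$, such that:*

1. *for $v\in\mathcal Q$, the power $\ell^N$ exactly divides $q_v-1$, and all units of $L$ are $\ell^N$-th powers at the places above $v$;*
2. *for $j$ prime to $\ell$, the module $H^1(\mathrm{Gal}_{L,S\cup\mathcal Q},R_N(\tilde\alpha\tilde\Xi^j))$ has length at most $b_0$.*

*Proof.* Let $k_0$ be the finite field generated by the values of $\chi$. The local cohomology of $\chi$ vanishes above $S$. So $\mathrm{Sel}=H^1(\mathrm{Gal}_{L,S},k_0(\chi))$ is the group of everywhere unramified classes. Let $\mathrm{Sel}^*\subset H^1(L,\chi^{-1}\mathrm{cyc})$ be the dual Selmer group.

The Greenberg–Wiles formula gives
$$\dim\mathrm{Sel}^*-\dim\mathrm{Sel}=\sum_{w\mid\infty}\dim H^0(L_w,\chi)\ge1.$$
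Choose $s$ with $\dim\mathrm{Sel}\le2s\le\dim\mathrm{Sel}^*$, and put $b_0=2s$.

Let $L_N$ be obtained from $L(\chi,\mu_{\ell^N})$ by adjoining the $\ell^N$-th roots of all $a\in L^\times$ whose divisor is divisible by $\ell^N$. The composition factors of $\mathrm{Gal}(L_N(\mu_{\ell^{N+1}})/L(\chi,\mu_\ell))$ are $1$ and $\mathrm{cyc}$. Moreover $\mu_{\ell^{N+1}}\not\subset L_N$.

The groups $\mathrm{Sel}$, $\mathrm{Sel}^*$ and their conjugates cut out extensions of $L(\chi,\mu_\ell)$. Their Galois groups are isotypic for $\chi^{\pm1}$ and $\chi^{\pm1}\mathrm{cyc}$. The six simple $\mathbb F_\ell[\mathrm{Gal}_L]$-modules just named are pairwise non-isomorphic. Indeed $\mathrm{cyc}$ is ramified at $\ell$, and $-1$ is not a power of $\ell$ modulo the order of $\chi$. So these extensions are linearly disjoint from each other and from $L_N(\mu_{\ell^{N+1}})$.

By Chebotarev's theorem we can choose split primes $w_1,\dots,w_s$ of $L$, which split completely in $L_N$ but not in $L(\mu_{\ell^{N+1}})$, with the following property. Evaluation at the $2s$ Frobenius elements of the $w_i$ and $\bar w_i$ is injective on $\mathrm{Sel}$ and surjective on $\mathrm{Sel}^*$. Let $\mathcal Q$ be the set of places below the $w_i$. Then (1) holds.

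By global reciprocity and the surjectivity, every class in $H^1(\mathrm{Gal}_{L,S\cup\mathcal Q},\chi)$ is unramified above $\mathcal Q$, and so lies in $\mathrm{Sel}$.

Since $w_i$ splits in $L_N$, class field theory gives a character $\psi_i$ of $\mathrm{Gal}_L$ of order $\ell^N$, totally ramified at $w_i$ and unramified elsewhere. Let $\Xi$ be the restriction of the Hecke character $\prod\psi_i$ to $T$. Then $\tilde\Xi$ has order $\ell^N$ on inertia at each place $w$ above $\mathcal Q$.

Put $D=(\mathcal O_N[1/\ell]/\mathcal O_N)(\tilde\alpha\tilde\Xi^j)$. At such a place $w$, the character $\tilde\alpha$ is trivial, $H^0(L_w,D)=D[\varpi]$ and $H^2(L_w,D)=0$. So $H^1(L_w,D)$ has length one. The kernel of $H^1(L_w,D[\varpi])\to H^1(L_w,D)$ is spanned by $(\tilde\Xi^j-1)/\varpi$, which is a ramified class.

Now consider the kernel of
$$H^1(\mathrm{Gal}_{L,S\cup\mathcal Q},D)\to\bigoplus_{w\mid\mathcal Q}H^1(L_w,D).$$
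An element of it killed by $\varpi$ comes from a class in $\mathrm{Sel}\otimes k$. That class is unramified at each $w$ and lies on a ramified line, so it is locally zero. By the injectivity it is zero. So the displayed map is injective and its source has length at most $2s$. The module in (2) is the $\ell$-torsion of the source, since $H^0(L,D)=0$. ∎

## 6. The kernel of a Lorentzian plane

We keep $P$, $L$ and $T$, and fix the following data.

- A finite set $S_1$ of places prime to $\ell$, containing those above $2$ and those ramified over $\mathbb Q$.
- A totally positive vector $x_0\in P$ such that $\Lambda_P=\mathcal O_Lx_0$ is a lattice, self-dual outside $S_1$.
- A level $U_T=\prod U_{T,v}$, which is pro-$p$ at the places in $S_1$ (with $p$ the residue characteristic) and maximal elsewhere.

We assume that $T(\mathfrak o)\cap U_T$ is generated by a unit $\varepsilon$ with $\mathrm{sgn}(\varepsilon)=1$ which is not an $\ell$-th power in $L$. Put $\mathcal C=T(\mathfrak o)\backslash T(\mathbb A)/U_T$, and let $\mathcal C_\ell$ be its largest quotient of $\ell$-power order.

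Call an odd character $\alpha$ of order prime to $\ell$ *admissible* if:

- for $v\in S_1$, its restriction to $U_{T,v}$ has order greater than $\ell+1$;
- at every other place $v$ where it ramifies, $\varepsilon$ has order prime to $\ell$ in $T(\mathbb F_{q_v})$.

Let $f\in\mathcal S(P)\otimes\mathcal O_N$ be fixed by $\varepsilon$ and by a level $K$. Its kernel lies in $H^1(\langle\varepsilon\rangle\backslash\mathbb D\times X_{1,K},\omega)$. The slant products with a point and with the circle are classes
$$\theta_0(f)\in H^1(X_{1,K},\omega\otimes R_N),\qquad\theta_1(f)\in H^0(X_{1,K},\omega\otimes R_N).$$

**Proposition 6.1.** *Let $\alpha$ be admissible. There is an integer $b$ such that, for every $N$, some even character $\Xi$ with $\Xi^{\ell^N}=1$ has the following property.*

*Let $\xi=\alpha\Xi^j$ with $j$ prime to $\ell$. There are $f\in\mathcal S(P)\otimes\mathcal O_N$, with $uf=\xi(u)f$ for $u\in U_T$, and a neat level $K$ fixing $f$. For every function $h:\mathcal C_\ell\to k$ there is a linear form $\lambda:H^1(X_{1,K},\omega\otimes R_N)\to R_N$ with*
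$$\lambda(\theta_0(tf))=\varpi^b\,\xi(t)h(t)\qquad(t\in T(\mathbb A)).$$
*We may take $f$ spherical at any given finite set of places outside $S_1$ where $\alpha$ is unramified.*

*Proof.* Let $\chi$ be the reduction of $\tilde\alpha$. The field $L(\chi,\mu_\ell)$ is abelian over $L$, and $\mu_\ell\not\subset L$. So $\varepsilon$ is not an $\ell$-th power in it. We can therefore choose a split place $\mathfrak q$ of $F$ such that:

- $q_{\mathfrak q}\equiv1\bmod\ell$;
- $\varepsilon$ is not an $\ell$-th power at the places above $\mathfrak q$;
- $\chi$ is unramified and $\chi^2$ is nontrivial at those places.

Let $S_\alpha$ be the set of places where $\alpha$ is nontrivial on $U_{T,v}$. The character $\chi$ ramifies at every place above $S_\alpha$. Apply Proposition 5.1 with $S=S_\alpha\cup\{\mathfrak q\}$ to get $b_0$, $\mathcal Q$ and $\Xi$. Put $S_2=S_\alpha\cup\mathcal Q$ and $R=R_N$. By construction,
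$$\varepsilon\text{ generates a group of pro-order prime to }\ell\text{ at every place above }S_2.\tag{6.1}$$

Define $f=\prod f_v$ as follows.

- For $v\in S_2$, take a small neighbourhood $\Omega_v$ of $x_0$. Put $f_v(ux)=\xi(u)^{-1}$ for $u\in U_{T,v}$ and $x\in\Omega_v$, and extend by zero.
- At $\mathfrak q$, identify $\Lambda_{P,\mathfrak q}$ with $\mathcal O_{\mathfrak q}^2$ so that $Q(a,a')=aa'$. Let $f_{\mathfrak q}$ be the characteristic function of $\mathcal O_{\mathfrak q}^\times\times\mathcal O_{\mathfrak q}$.
- Elsewhere, let $f_v$ be the characteristic function of $\Lambda_{P,v}$.

Then $f(t^{-1}x_0)=0$ unless $t\in U_T$. Take $K$ to be a deep principal congruence subgroup at $S_2$, Iwahori at $\mathfrak q$, and hyperspecial elsewhere. By Lemma 3.1(2), the class $\xi(t)^{-1}\theta_i(tf)$ depends only on the image of $t$ in $\mathcal C$. Put
$$g_i=\sum_{t\in\mathcal C}\xi(t)^{-1}\theta_i(tf)\qquad(i=0,1).$$

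**Step 1.** *The form $g_1$ is nonzero modulo $\varpi$.*

Apply Proposition 4.1 with $n=r=1$. The vectors of norm $Q(x_0)$ in $P_{\mathfrak o}$ form a torsor under $T(\mathfrak o)$. The intersection number attached to $\gamma x_0$ is $\mathrm{sgn}(\gamma)$, up to a fixed sign. So a multiple of the expansion of $g_1$ has $Q(x_0)$-th coefficient
$$\sum_{t\in T(\mathbb A)/U_T}\xi(t)^{-1}f(t^{-1}x_0)=1.$$

**Step 2.** *If $a\in R$ and $ag_0=0$, then $ag_1$ deforms to first order at $\mathfrak q$.*

Fix a surjection $\log:\mathcal O_{\mathfrak q}^\times\to\mathbb F_\ell$. Applied to a diagonal entry, it defines a subgroup $K'\subset K$ of index $\ell$ and a class $\kappa\in H^1(X_{1,K},\mathbb F_\ell)$. Let $\delta$ generate $K/K'$.

Let $f^\flat$ be obtained from $f$ by multiplying $f_{\mathfrak q}$ by the logarithm of the first coordinate. After a Fourier transform in the second coordinate, $\mathrm{SL}_2(F_{\mathfrak q})$ acts linearly. So $Rf+Rf^\flat$ is stable under $K\times\langle\varepsilon\rangle$. It is an extension of $R$ by $R$ with class $\pm\kappa\pm\log(\varepsilon)\,\kappa_0$, where $\kappa_0$ generates the first cohomology of the circle.

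The kernel $\theta$ is defined on all of this extension. So the cup product of $\theta(f)$ with the extension class vanishes, that is,
$$\log(\varepsilon)\,\theta_0(f)=\pm\,\kappa\cup\theta_1(f).$$
The same relation holds for every $tf$. Thus $ag_0=0$ implies $\kappa\cup ag_1=0$. This means that
$$ag_1=(\delta-1)\tilde g\quad\text{for some }\tilde g\in H^0(X_{1,K'},\omega\otimes R).\tag{6.2}$$

**Step 3.** *If $ag_0=0$, then $\varpi^{b_0}a=0$.*

Consider the algebra generated on $H^0(X_{1,K'},\omega\otimes R)$ by $\delta$, the operator $U_{\mathfrak q}$, and the spherical Hecke operators of $\mathrm{SL}_2$. By (3.2), $g_1$ is an eigenform for the spherical operators, with parameter $\mathrm{Ind}_L^F\tilde\xi\oplus\eta$. Let $\mathbf T$ be a local factor of this algebra at which $g_1$ is nonzero modulo $\varpi$. Replace $g_1$ and $\tilde g$ by their components there.

*Galois representations.* Multiplication by a power of the Hasse invariant makes $\mathbf T$ a quotient of a local Hecke algebra $\widetilde{\mathbf T}$ of Hilbert cusp forms of high weight in characteristic zero. Each eigenform extends to $\mathrm{GL}_2$, and so has a projective Galois representation. Its adjoint representation $\mathrm{Ad}$ has traces in $\widetilde{\mathbf T}$. The restriction of the projective representation to $\mathrm{Gal}_L$ has a unique lift to $\mathrm{GL}_2$ with residual trace $\chi+1$ and determinant $\tilde\alpha$.

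The trace $\tau$ of these lifts takes values in $\widetilde{\mathbf T}$. If $\chi(\gamma)\neq-1$, this follows from Hensel's lemma and $\tau^2=\tilde\alpha\cdot(\mathrm{tr\,Ad}+1)$. If $\chi(\gamma)=-1$, choose $\gamma'$ with $\chi(\gamma')\ne\pm1$ and use
$$\tau(\gamma)\tau(\gamma')=\tau(\gamma\gamma')+\tilde\alpha(\gamma')\tau(\gamma\gamma'^{-1}).$$
So we get a pseudocharacter $\tau:\mathrm{Gal}_L\to\mathbf T$ determined by $\mathrm{tr\,Ad}$. It is unramified outside $S_2$, $\mathfrak q$ and $\ell$.

Since $\chi^2\neq1$ above $\mathfrak q$, all the eigenforms are principal series at $\mathfrak q$, with residually distinct eigenvalues of $U_{\mathfrak q}$. By local-global compatibility, $\mathrm{tr\,Ad}=\mu+1+\mu^{-1}$ at $\mathfrak q$ for a character $\mu:F_{\mathfrak q}^\times\to\mathbf T^\times$. This character gives the diamond operators on units and, up to normalization, $U_{\mathfrak q}$ on a uniformizer. In particular $\mathbf T$ is generated by traces, so it acts on $g_1$ through a homomorphism $\pi_1:\mathbf T\to R$.

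*Unramifiedness at $\ell$.* The theorem of Deo, Dimitrov and Wiese [DDW] says that the pseudorepresentation valued in the Hecke algebra of $\mathrm{GL}_2$, in parallel weight one with torsion coefficients and level $\Gamma_1(\mathfrak n)$ prime to $\ell$, is unramified at $\ell$. The hypothesis that $\ell-1$ not divide the ramification indices holds here.

To pass to $\mathrm{SL}_2$, conjugate our forms to a level $\Gamma_1(\mathfrak n)$. Forms for $\mathrm{GL}_2$ are those invariant under the totally positive units. By Chevalley's theorem there is an ideal $\mathfrak n'$ prime to $\ell$ such that the units congruent to $1$ modulo $\mathfrak n'$ act trivially on our forms.

Given an index $\nu\ne0$, keep only the Fourier coefficients whose index is congruent to $\nu$ modulo the prime-to-$\ell$ part of $\nu\mathfrak n'$. Then sum over the totally positive units modulo $\mathfrak n'$. This produces a form for $\mathrm{GL}_2$ of level prime to $\ell$. The operation preserves the $\nu$-th coefficient and commutes with almost all Hecke operators of $\mathrm{SL}_2$.

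Finitely many of these maps are jointly injective on our non-Eisenstein space. So $\mathrm{tr\,Ad}$, and hence $\tau$, is unramified at $\ell$.

*The reducibility ideal.* Let $I\subset\mathbf T$ be the smallest ideal modulo which $\tau$ is a sum of two characters. We claim that $\delta-1\in I$.

Modulo $I$, let $\boldsymbol\chi$ be the ratio of the two characters which lifts $\chi$. At the two places above $\mathfrak q$ it equals $\mu$ and $\mu^{-1}$, and the two images of $\varepsilon$ there are mutually inverse. Apply the reciprocity law for the unit $\varepsilon$ to $\boldsymbol\chi\tilde\alpha^{-1}$, which has $\ell$-power order. By (6.1) and unramifiedness at $\ell$, only the places above $\mathfrak q$ contribute. We find $\delta^{2\log\varepsilon}\equiv1\bmod I$. Since $\log\varepsilon\neq0$, the claim follows.

By [BC1, §§1.4–1.5], the ideal $I$ is the image of $\mathsf B\otimes\mathsf C$ for finite $\mathbf T$-modules $\mathsf B$ and $\mathsf C$. The pseudocharacter $\pi_1\circ\tau$ is a sum of characters with ratio $\tilde\xi$. So the same reference gives an injection
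$$\mathrm{Hom}_{\mathbf T}(\mathsf B,R)\hookrightarrow H^1\big(\mathrm{Gal}_{L,S\cup\mathcal Q},R(\tilde\xi)\big).$$
Hence $\mathsf B\otimes_{\pi_1}R$ has length at most $b_0$. The Fitting ideal of $\mathsf B$ therefore contains an element $y$ with $\pi_1(y)=\varpi^{b_0}$. This element kills $\mathsf B$, hence $I$, hence $\delta-1$. Applying $y$ to (6.2) gives $\varpi^{b_0}ag_1=0$. By Step 1, $\varpi^{b_0}a=0$.

**Step 4.** *Construction of $\lambda$.*

Let $J$ be the kernel of the map
$$R[\mathcal C]\to H^1(X_{1,K},\omega\otimes R),\qquad [t]\mapsto\xi(t)^{-1}\theta_0(tf).$$
For a good split place $v$, let $t_v\in T(F_v)=F_v^\times$ be a uniformizer. By Hecke equivariance, $J$ is stable under $\xi(t_v)[t_v]+\xi(t_v)^{-1}[t_v]^{-1}$.

By Chebotarev's theorem, $t_v$ takes every value in $\mathcal C$. For a fixed value, $\xi(t_v)$ ranges over a coset of $\xi(U_T)$, and this group contains an element whose square is not $1$ modulo $\varpi$. Taking linear combinations, we see that $J$ is an ideal.

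Let $J_0=J\cap R[\mathcal C_\ell]$, where $R[\mathcal C_\ell]$ is viewed as a direct factor of $R[\mathcal C]$. By Step 3, the $\mathcal C_\ell$-invariants of $J_0$ have length at most $b_0$. So $J_0$ has length at most $b=b_0|\mathcal C_\ell|$. The linear form $[t]\mapsto\varpi^bh(t)$ therefore kills $J$. Since $R$ is self-injective, it extends to the required $\lambda$. ∎

## 7. Galois representations in coherent cohomology

**Proposition 7.1.** *Let $K$ be neat and $j<n[F:\mathbb Q]-1$. Consider a system of Hecke eigenvalues in $H^j(X_{n,K},\mathcal M_V\otimes k)$. There is a semisimple representation of $\mathrm{Gal}_F$ with the following properties.*

1. *It is unramified above each prime $p\nmid2\ell$ at which $F$, $V$ and $K$ are unramified. There its Frobenius eigenvalues are $q_v^{(m-2)/2}$ times those of the Satake parameter.*
2. *It preserves a perfect pairing of sign $(-1)^m$ with multiplier $\mathrm{cyc}^{m-2}$.*

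*Proof.* Suppose first that $m$ is even, so that $\mathcal M_V=\omega^{m/2}$. The boundary of the minimal compactification has codimension $n[F:\mathbb Q]$. In degrees less than this codimension minus one, Lan's higher Koecher principle [La2] identifies the cohomology of an automorphic bundle with that of its canonical extension. By Serre duality, the eigenvalues then occur in the cohomology of a subcanonical extension $(\omega^a)^{\rm sub}\otimes k$.

Boxer [Bo, §1.5 and Ch. 6] proves that such a group is a Hecke subquotient of the integral cusp forms of weight $a+a'$, for arbitrarily large $a'$; see also [GK]. So the eigenvalues are the reduction of those of a holomorphic cusp form of large scalar weight.

Now let $m$ be odd. By Lemma 3.1, $\mathcal M_V=\omega^{(m+1)/2}\otimes\mathcal M_{\langle1\rangle}^{-1}$. The bundle $\mathcal M_{\langle1\rangle}$ has square $\omega$. It is generated by the sections $\mathrm{ev}(f)$, which are the classical theta constants.

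At deep enough level their squares have no common zero on the minimal compactification, because they restrict on each boundary stratum to the squares of the theta constants of the abelian part. By normality, $\mathcal M_V$ extends to a Hecke-equivariant line bundle on the minimal compactification. We may pass to such a level by the Hochschild–Serre spectral sequence.

Lan's theorem is local on the minimal compactification. Boxer's proof uses exact sequences of sheaves on it, given by generalized Hasse invariants, together with Serre vanishing. Both are preserved on tensoring with an equivariant line bundle. So we again reach a holomorphic cusp form of large weight, now half-integral.

Such a cusp form has an Arthur parameter, by [Ar] for $\mathrm{Sp}_{2n}$ and by [GI, Theorem 1.1] for the metaplectic group. The parameter is orthogonal in the first case and symplectic in the second. It has the infinitesimal character of the form; in the second case this holds because the parameter is obtained from a theta lift.

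Its cuspidal constituents are thus self-dual and regular algebraic up to twist. They have Galois representations, compatible at all unramified places [CH], with the expected signs [BC2]. Take their sum with the appropriate cyclotomic twists, reduce, and semisimplify. ∎

## 8. Construction of the Galois representation

*Proof of Theorem C.* Let $\Sigma_0$ be the set of places above $\ell p$. After conjugating $U$ and $\Lambda$ away from $\Sigma_0$, we may assume that $\varphi$ is non-congruence on the identity component. It stays so on the corresponding congruence subgroup of $\mathrm{Spin}(V)$, since $\ell$ is odd. Corollary 2.2, applied to a suitable $\mathbb F_\ell$-linear projection of $\varphi$, gives $\gamma$ and $V=W\oplus P$. Put $T=\mathrm{SO}(P)$ and $r=m-2$, so that $n=r+5$. All auxiliary places below are chosen outside $\Sigma_0$.

**The level on $T$.** Let $S_1$ consist of the places above $S_{\rm bad}$ and those where $\Lambda_v$ does not split along $W\oplus P$. At each of them, $T(F_v)\cap U_v$ has pro-order prime to $\ell$. Above $S_{\rm bad}$ this holds by the assumption of §1. Elsewhere, an element $\zeta$ of order $\ell$ would give the projector $\ell^{-1}\sum\zeta^i$ onto $W$, which would split $\Lambda_v$.

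Add to $S_1$ one split place with $q_v\not\equiv1\bmod\ell$, lying below a suitable narrow ideal class of $L$. Then $\Lambda\cap P$ is generated outside $S_1$ by a totally positive vector $x_0$.

Shrink $U\cap T(\mathbb A)$ at $S_1$, by an index prime to $\ell$, to a level $U_T$ as in §6. Shrinking further above $2$, we ensure that the generator $\varepsilon$ has $\mathrm{sgn}(\varepsilon)=1$. A power of $\gamma$ with exponent prime to $\ell$ is a power of $\varepsilon$. So $\varphi(\varepsilon)\ne0$, and $\varepsilon$ is not an $\ell$-th power.

**The characters.** Put $\mathcal C^+=T(\mathfrak o)^+\backslash T(\mathbb A)/U_T$. For $t\in\mathcal C^+$, let $\mathrm{per}(t)$ be the period of $\varphi$ on the closed geodesic $\langle\varepsilon\rangle\backslash(\mathbb D\cap P_{v_0})\times\{t\}$. We have $\mathrm{per}(1)\ne0$. The geodesic for $-t$ is the image under $\iota$ of the geodesic for $t$, so $\mathrm{per}(-t)=-\mathrm{per}(t)$.

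Hence there are an odd character $\psi$ of $\mathcal C^+$ of order prime to $\ell$ and a function $h:\mathcal C_\ell\to k$ such that
$$\sum_{t\in\mathcal C^+}\mathrm{per}(t)\,\psi(t)\,h(t)\ne0.\tag{8.1}$$

For each $v\in S_1$ choose a character of $U_{T,v}$ whose sixth power has order greater than $\ell+1$. By Schinzel's theorem [Sz], every large integer is the exact order of $\varepsilon$ modulo some prime. So there is one further place, where $\varepsilon$ has order prime to $\ell$, at which a tame character cancels the value of these characters on $\varepsilon$. The product extends to an even character $\zeta$ of order prime to $\ell$. Put
$$\alpha=\psi^{-1}\zeta^3,\qquad\beta=\psi\zeta^{-2}.$$
Both are admissible, and $\alpha^2\beta^3=\psi$.

Apply Proposition 6.1 to $\alpha$ and to $\beta$, with a common $b$. Choose $N$ with $5b<\ell^{N-1}(\ell-1)$, and let $\Xi$ and $\Xi'$ be the resulting characters. The five characters
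$$(\xi_1,\dots,\xi_5)=(\alpha\Xi,\ \alpha\Xi^{-1},\ \beta\Xi',\ \beta\Xi',\ \beta\Xi'^{-2})$$
have product $\psi$. Let $f_i$ and $K_i$ be the corresponding functions and levels. Let $\lambda_i$ be the corresponding linear forms, taken for the function $h$ when $i=1$ and for the constant $1$ otherwise. The function $f_P=f_1\otimes\dots\otimes f_5$ is invariant under $U_T$.

Put $X'=\prod X_{1,K_i}$, and consider
$$\vartheta=\sum_{t\in\mathcal C^+}\mathrm{per}(t)\,\theta_0(tf_1)\boxtimes\dots\boxtimes\theta_0(tf_5)\in H^5(X',\omega\otimes R_N).$$
Since $R_N$ is self-injective, each $\lambda_i$ is a morphism $R\Gamma\to R_N[-1]$ in the derived category. Their tensor product sends $\vartheta$ to $\pm\varpi^{5b}$ times the sum (8.1). Hence $\vartheta\ne0$.

**The Fourier–Jacobi coefficient.** Let $B$ be the product of the five universal abelian schemes over $X'$. Choose a basis $x$ of $W$ which spans a lattice $\Lambda_W$ equal to $\Lambda\cap W$ at $\Sigma_0$, and put $\nu=Q(x)$.

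Choose a $U_T$-stable lattice $\Lambda_P'$, equal to $\Lambda\cap P$ at $\Sigma_0$, such that $f_P$ is a section of $\Theta(B,\Lambda_P')\otimes\omega$. Put $\Lambda^0=\Lambda_W\oplus\Lambda_P'$ and $\Theta_W=\Theta(B,\Lambda_W)$. Define
$$f''=\mathrm{id}_{\Theta_W}\otimes f_P\in H^0\big(X',\Theta(B,\Lambda^0)\otimes\Theta_W^\vee\otimes\omega\big).$$

Take a sufficiently divisible integer $M$ prime to $\ell p$. At the places dividing $M$, let $U'_v$ be the product of $U_{T,v}$ and the principal congruence subgroup of level $M$ for $\Lambda^0$. Elsewhere put $U'_v=U_v$. Then $U'\subset U$, the group $U'$ fixes $f''$, and $U'\cap T(\mathbb A)=U_T$.

By Witt's theorem there is a $U'$-stable compact open subset of $(\widehat\Lambda^0)^r$, equal to $\Lambda_v^r$ for $v\nmid M$, whose points of norm $\nu$ form the single orbit $U'x$. Let $f'$ be its characteristic function.

Let $\sigma\in H_r(Y_{U'},k)$ be Poincaré dual to the pullback of $\varphi$. By Proposition 4.1(1), the section $s(f'\otimes f'')$ is $U'$-invariant. On the component of $Y_{U'}$ indexed by $g\in G(\mathbb A)$, its translate is $s(gf'\otimes gf'')$.

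A tuple $x'$ contributing to Proposition 4.1(2) on that component can be written
$$x'=\gamma_1^{-1}x=gu^{-1}x\qquad\text{with }\gamma_1\in G(\mathfrak o)^+,\ u\in U'.$$
The element $t=\gamma_1gu^{-1}$ lies in $T(\mathbb A)$. This gives a bijection from the set of contributing orbits, over all components, to $\mathcal C^+$.

The intersection number attached to $x'$ is $\mathrm{per}(t)$, up to a fixed sign. By Lemma 3.1(2), we have $(cx')^*(gf'')=(cx)^*(tf'')$. Now $cx$ identifies $C$ with $B\otimes\Lambda_W$, and $\Psi_\nu$ with $\mathcal L$. So the $\nu$-th coefficient of $\theta(s(f'\otimes f''))/\sigma$ is, up to a unit,
$$\mathrm{id}\otimes\vartheta\in H^5\big(X',\Theta_W\otimes\Theta_W^\vee\otimes\omega\otimes R_N\big).$$
The rank of $\Theta_W$ is prime to $\ell$. Taking the trace shows that this class is nonzero.

**Conclusion.** The section $s(f'\otimes f'')$ takes values in $\Theta(A,\Lambda^1)^{U'}$, for a lattice $\Lambda^1$ equal to $\Lambda$ away from $M$. The nonzero class just computed is therefore obtained, by pullback and contraction, from the slant product of the tautological kernel with $\sigma$. That slant product lies in
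$$H^5\big(X_n,(\Theta(A,\Lambda^1)^{U'})^\vee\otimes k\big).$$
So it is nonzero. By §3 it is an eigenclass with parameters (3.2) away from $M$.

On a finite Galois cover $X_{n,K}$ of level a power of $M$, the coefficient bundle is a sum of copies of $\mathcal M_V$. By the Hochschild–Serre spectral sequence, the eigenvalues occur in $H^j(X_{n,K},\mathcal M_V\otimes k)$ for some $j\le5$. This is all that the proofs of Theorems A and B use.

To obtain $j=5$, suppose that the eigenvalues occur in degree $j<5$. We allow $X_{n,K}$ to be a stack and $\mathcal M_V$ to be twisted by a finite-dimensional smooth representation of $K$, as in the display above, which is the sense in which Theorem C is to be read. The displayed class then has the required degree. ∎

*Proof of Theorem B.* By §1 we may assume that $\mathfrak m$ kills a non-congruence class $\varphi\in H^1(Y_U,k)$ which is an eigenvector for $\iota$. Fix a prime $p\notin S_{\rm bad}\cup\{\ell\}$. After a quadratic twist unramified above $\ell p$, we may assume that $\iota\varphi=-\varphi$.

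Let $\chi$ be a quadratic character, unramified at $\ell$ and trivial at $v_0$. Apply the preceding construction to the twist of $\varphi$ by $\chi$. Since $5<n[F:\mathbb Q]-1$, Proposition 7.1 applies. After twisting by $\eta$, we get a semisimple representation $\mathcal R_\chi$. At almost all $v$ its Frobenius eigenvalues are $\chi(v)$ times the roots of $\Phi_v \bmod \mathfrak m$, together with the eigenvalues of
$$\mathcal I=\bigoplus_{i=-4}^{m+2}\mathrm{cyc}^i.$$
For $\chi=1$ this holds at all places above $p$, and $\mathcal R_1$ is unramified there.

Let $F'$ be the field cut out by $\mathcal R_1$ and $\mathrm{cyc}$. Choose $\chi$ whose quadratic field is not contained in $F'$. The characteristic polynomials of $\mathcal R_\chi$ factor through $\mathrm{Gal}(F'/F)\times\{\pm1\}$. By semisimplicity, so does $\mathcal R_\chi$.

Write $\mathcal R_\chi=(\rho\otimes\chi)\oplus\rho'$, where $\rho$ and $\rho'$ are representations of $\mathrm{Gal}(F'/F)$. Comparing Brauer characters on the two cosets gives
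$$\rho+\rho'=\mathcal R_1,\qquad-\rho+\rho'=\mathcal I-(\mathcal R_1-\mathcal I).$$
Hence $\mathcal R_1\simeq\rho\oplus\mathcal I$.

Thus $\rho$ has the required characteristic polynomials at almost all places, including those above $p$. By the Chebotarev and Brauer–Nesbitt theorems it does not depend on $p$. This proves condition (1) in the definition of an attached representation.

A semisimple representation which is self-dual for a given multiplier has a pairing of a given sign exactly when its self-dual constituents of the opposite sign have even multiplicity. This holds for $\mathcal R_1$ and for $\mathcal I$, hence for $\rho$. This proves condition (2). ∎

*Proof of Theorem A.* By Lemma 1.1, Theorem B and Poincaré duality, we may assume that $\mathfrak m$ occurs only in $H^2(Y_U,k)$. Then $H^2(Y_U,W(k))_{\mathfrak m}$ is nonzero and torsion-free. So $\mathfrak m$ is the reduction of the eigenvalues of an automorphic representation of $G$ with the infinitesimal character of the trivial representation.

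Shin [Sh] attaches a Galois representation, compatible at the unramified places, to a discrete automorphic representation of any inner form of an odd special orthogonal group with regular algebraic infinitesimal character. Here it is four-dimensional and symplectic. Its semisimplified reduction is attached to $\mathfrak m$. ∎
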